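\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\bd}{\partial}
\DeclareMathOperator{\inte}{int}
\DeclareMathOperator{\spn}{span}

\title{Flat closing for convex projective manifolds of dimension at most five}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the fundamental group of a closed properly convex projective manifold of dimension at most five either is word hyperbolic or contains $\Z^2$. In every dimension $n$, we show that the group contains $\Z^2$ if the largest faces in the boundary of the universal cover have dimension $1$ or $n-2$.
\end{abstract}

\maketitle

\section{Introduction}

In \cite{Be1}, Benoist proved that a discrete group $\Gamma$ acting cocompactly on a properly convex domain $\Omega\subset\RP^n$ is word hyperbolic exactly when $\Omega$ is strictly convex. One says that $\Gamma$ \emph{divides} $\Omega$. The projective flat closing problem asks whether $\Gamma$ must contain $\Z^2$ when $\Omega$ is not strictly convex. The answer is yes for $n\le 3$ (Benoist \cite{Be4}), when $\Omega$ contains a properly embedded simplex of codimension one (Bobb \cite{Bo}), and when the maximal simplices are assumed to be isolated (Islam and Zimmer \cite{IZ}). To our knowledge the problem was open for every $n\geq 4$. See \cite{Sc,BS,KK} for its Riemannian and CAT(0) versions.

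We settle the problem for $n=4$ and $n=5$. Our results are the following; the terms are defined in Section 2.

\begin{thm}\label{thm1}
Let $\Gamma$ divide $\Omega\subset\RP^n$, and suppose that the largest dimension of a face in $\bd\Omega$ is $k\geq1$.
\begin{enumerate}
\item[(a)] The properly embedded $(k+1)$-simplices of $\Omega$ are periodic and lie in finitely many $\Gamma$-orbits.
\item[(b)] If $\Omega$ is irreducible and $k=n-2$, then the $k$-cones of $\Omega$ are periodic and lie in finitely many $\Gamma$-orbits.
\end{enumerate}
If $k=1$ or $k\geq n-2$, then $\Gamma$ contains $\Z^2$.
\end{thm}

\begin{thm}\label{thm2}
If $\Gamma$ divides $\Omega\subset\RP^n$ and $n\le5$, then either $\Gamma$ is word hyperbolic or $\Gamma$ contains $\Z^2$.
\end{thm}

We do not settle the remaining cases, which are $n\geq6$ with $2\le k\le n-3$.

The method comes from Breslin's proof that boundary leaves of small curvature laminations have nontrivial fundamental group \cite{Br}. A leaf with too little symmetry has translates that come arbitrarily close to it. Breslin follows two close leaves until they are a fixed distance apart, and obtains a configuration of definite size that is incompatible with finite volume. We do the same with cones in place of leaves. We take a limit of the configurations, and the bound on the dimension of faces takes the place of his separation property for three planes. In dimension five the leaves are followed in two directions at once, by a device we borrow from the study of nonexpansive lines \cite{BL}.

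\section{Examples}

Let $K\subset V=\R^{n+1}$ be a closed cone over $\overline\Omega$. It is \emph{sharp}, meaning that it contains no line. We lift $\Gamma$ to a subgroup of $SL^{\pm}(V)$ preserving $K$. By Selberg's lemma we may assume that $\Gamma$ is torsion free. A \emph{face} is a closed face of $K$ other than $0$ and $K$. A \emph{section} is a cone $K\cap W$, where $W$ is a subspace meeting $\inte K$. Dimensions of faces and sections are projective dimensions. A properly embedded simplex is the same thing as a simplicial section.

Throughout, $k\geq1$ is the largest dimension of a face. A \emph{$k$-cone} is a section together with a splitting $W=U\oplus L$ such that $\dim U=k+1$, $\dim L=1$, and
\[
K\cap W=(K\cap U)\oplus(K\cap L).
\]
We call $F=K\cap U$ the \emph{base} and $K\cap L=\R_+w$ the \emph{apex}. The base lies in $\bd K$, so by the maximality of $k$ it is a face. For the same reason, any nonzero functional in the dual cone $K^*$ that vanishes on $F$ vanishes nowhere else on $K$.

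A section, with any extra structure it carries, is \emph{periodic} if its stabilizer acts cocompactly on the corresponding open subset of $\mathbb{P}(W)$. A family of sections is \emph{locally finite} if each compact subset of $\Omega$ meets finitely many of them. A locally finite $\Gamma$-invariant family consists of finitely many orbits of periodic sections.

The domain $\Omega$ is \emph{reducible} if $K$ is a nontrivial direct sum of cones. The dual domain $\Omega^*$ is also divided by $\Gamma$, and it is irreducible, or symmetric, exactly when $\Omega$ is.

\medskip
\noindent\textit{Irreducible nonsymmetric domains.}
Examples that are not strictly convex were constructed by Benoist \cite{Be4} in low dimensions, and by Blayac and Viaggi \cite{BV} in all dimensions $n\geq3$. Blayac \cite{Bl} proved that if $\Omega$ is divisible, irreducible and not symmetric, then the attracting fixed points of its proximal automorphisms are dense in $\bd\Omega$. These points are extreme. Hence for such a domain
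\begin{equation}\label{blayac}
\text{the extreme points of $\overline\Omega$ are dense in $\bd\Omega$.}
\end{equation}

\medskip
\noindent\textit{Symmetric domains.}
An irreducible symmetric cone with $k\geq1$ consists of the positive semidefinite Hermitian $m\times m$ matrices over a real division algebra of dimension $a$, with $m\geq3$. Its largest faces span subspaces of codimension $1+(m-1)a$, so $k\le n-3$. The only example with $n\le5$ is the real one with $m=3$, where $n=5$ and $k=2$. Here the block diagonal matrices form a $2$-cone, which has uncountably many images under $SL_3(\R)$. So Theorem \ref{thm1}(b) does not extend to $k=n-3$. In this example $\Gamma$ is a cocompact lattice in a group of real rank two, so it contains $\Z^2$ \cite{PR}.

\medskip
\noindent\textit{Reducible domains.}
The following fact goes back to Vey \cite{Ve}. We include a proof.

\begin{lem}\label{join}
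If $G$ divides a reducible domain $D$ of dimension at least two, then $G$ contains $\Z^2$.
\end{lem}

\begin{proof}
After passing to finite index, $G$ is torsion free and preserves the two summands of some splitting. Let $a_t$ multiply them by $e^t$ and $e^{-t}$. By cocompactness, $a_t=g_tb_t$ with $g_t\in G$ and with $b_t$ in a compact set of automorphisms of $D$ that preserve the summands. So $G$ contains elements $z=g_t^{-1}g_s=b_tb_s^{-1}a_{s-t}$ with $s-t$ arbitrarily large and $b_tb_s^{-1}$ arbitrarily close to the identity. The commutators of $z$ with a fixed finite generating set are then close to the identity, hence trivial. Thus $G$ has a central element $z$ of infinite order.

If $G$ contains no $\Z^2$, then every element has a power in $\langle z\rangle$. The quotient of $G$ by its center is then a finitely generated linear torsion group, and so is finite by Schur's theorem. Hence $G$ is virtually cyclic, which is impossible since $\dim D\geq2$.
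\end{proof}

In particular, $\Gamma$ contains $\Z^2$ as soon as one $k$-cone is periodic.

\section{Proof of Theorem \ref{thm1}}

Write $y\le z$ if $z-y\in K$. For $x\in\inte K$ define the \emph{order norm}
\[
\|z\|_x=\min\{\lambda\geq0:-\lambda x\le z\le\lambda x\}.
\]
Closed sets will converge in the Hausdorff topology on compact sets. We use two standard facts. Passing to the dual cone is continuous. If $W_i\to W$ and $W$ meets $\inte K$, then $K\cap W_i\to K\cap W$.

We first construct $k$-cones, using a principle of Benz\'ecri \cite{Bz}.

\begin{lem}\label{benz}
Let $K\cap W$ be a section and let $g_i\in GL(W)$. If $g_i(K\cap W)$ converges to a sharp cone $K'$ with nonempty interior in $W$, then $K'$ is linearly isomorphic to a section.
\end{lem}

\begin{proof}
Fix $y\in\inte K'$. Pass to a subsequence and choose $\gamma_i\in\Gamma$ and $\lambda_i>0$ so that the maps $h_i=\lambda_i\gamma_ig_i^{-1}:W\to V$ satisfy $h_iy\to x\in\inte K$. Each $h_i$ is isometric from the order norm of $g_i(K\cap W)$ at $y$ to $\|\cdot\|_{h_iy}$. Both sequences of norms converge to norms, so a subsequence of $h_i$ converges to an injective map $h$. If $z\in\inte K'$, then $hz\in K$. If $hz\in\inte K$, then $z\in K'$. Hence $hK'=K\cap hW$.
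\end{proof}

\begin{lem}\label{zoom}
Let $G$ be a face with span $B$, and let $A$ be a subspace with $A\cap B=0$ such that $A\oplus B$ meets $\inte K$. Suppose that the projection onto $A$ along $B$ maps $K\cap(A\oplus B)$ into $K$. Then $(K\cap A)\oplus G$ is linearly isomorphic to a section.
\end{lem}

\begin{proof}
The cones $\{a+b: ta+b\in K\}$, where $a\in A$ and $b\in B$, are linear images of $K\cap(A\oplus B)$. As $t$ decreases to $0$ they decrease to $(K\cap A)\oplus G$. Apply Lemma \ref{benz}.
\end{proof}

Taking $A=\R x$ with $x\in\inte K$, we see that every $k$-dimensional face is isomorphic to the base of a $k$-cone. In particular $k$-cones exist.

\begin{lem}\label{compact}
Suppose that $k$-cones $C_i$ contain points $x_i\to x\in\inte K$. Then, along a subsequence, the subspaces $U_i$ and $L_i$ converge to those of a $k$-cone containing $x$, and the bases converge to its base. If the $C_i$ are simplices, so is the limit.
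\end{lem}

\begin{proof}
The projection $\pi_i$ onto $L_i$ along $U_i$ satisfies $0\le\pi_iy\le y$ for $y\in K\cap W_i$. So it has norm at most one for $\|\cdot\|_{x_i}$. Along a subsequence, $W_i\to W$ and $\pi_i$ converges to a rank one projection of $W$ satisfying the same inequalities on $K\cap W$. This is the required splitting. For simplices, apply the argument to each of the $k+2$ coordinate projections.
\end{proof}

Next we show that the apex of a $k$-cone is as singular as a point of $\bd K$ can be. Put $w^\perp=\{\phi\in K^*:\phi(w)=0\}$, and let $N_w\subset V$ be the common kernel of these functionals.

\begin{lem}\label{apex}
The largest dimension of a face of $K^*$ is also $k$. For a $k$-cone with base $F=K\cap U$ and apex $\R_+w$, the following hold.
\begin{enumerate}
\item[(i)] Restriction is an isomorphism from $\spn w^\perp$ to $U^*$ taking $w^\perp$ onto $F^*$.
\item[(ii)] $V=U\oplus N_w$, and the projection onto $U$ maps $K$ onto $F$.
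\item[(iii)] $K\cap N_w=\R_+w$. In particular the apex is a face.
\end{enumerate}
\end{lem}

\begin{proof}
Extend $\phi\in F^*$ to $W$ by $\phi(w)=0$. It is nonnegative on $K\cap W$, and $W$ meets $\inte K$, so it extends to an element of $K^*$ by the Hahn--Banach theorem. Thus $w^\perp$ restricts onto $F^*$, and $K^*$ has a face of dimension at least $k$. Exchanging $\Omega$ and $\Omega^*$ proves the first statement. It follows that $w^\perp$ has dimension exactly $k$, which gives (i). Part (ii) is the dual form of (i).

By (ii), Lemma \ref{zoom} applies to $A=U$ and the face $G=K\cap N_w$. So $F\oplus G$ is isomorphic to a section. If $G$ were not a ray, the sum of $F$ and an extreme ray of $G$ would give a convex subset of $\bd\Omega$ of dimension $k+1$. This is impossible, which proves (iii).
\end{proof}

\begin{lem}\label{dual}
If two distinct $k$-cones of $\Omega$ have the same base, then two distinct $k$-cones of $\Omega^*$ have the same apex. The same is true with base and apex exchanged.
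\end{lem}

\begin{proof}
Given a $k$-cone $F\oplus\R_+w$, choose a nonzero $\ell\in K^*$ vanishing on $F$. By Lemma \ref{apex}(i), restriction to $W$ is injective on the span of $w^\perp\oplus\R_+\ell$ and maps this cone onto $(K\cap W)^*$. So $w^\perp\oplus\R_+\ell$ is the intersection of $K^*$ with its span. It has dimension $k+1$, so it meets $\inte K^*$, and it is a $k$-cone of $\Omega^*$. Its base $w^\perp$ determines $\R_+w$ by Lemma \ref{apex}(iii), and its apex determines $F=K\cap\ker\ell$. Both statements follow.
\end{proof}

We now measure how far apart two cones are near a point of $\Omega$. For subspaces $A,A'$ of equal dimension, let $\rho_x(A,A')$ be the Hausdorff distance between their unit balls in the norm $\|\cdot\|_x$. This is continuous in all variables, invariant under $\Gamma$, and unchanged when $x$ is rescaled.

\begin{lem}\label{asym}
Let $u$ be in the relative interior of a face $G$. Let $x_i\in\inte K$ satisfy $x_i\geq u$ and $x_i\to u$. If $G\subset A$ and $\rho_{x_i}(A,A')\le1/2$ for all $i$, then $G\subset A'$.
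\end{lem}

\begin{proof}
Let $B=\spn G$, with the order norm of $G$ at $u$. Let $y$ be in its unit ball. Then $\|y\|_{x_i}\le1$, so there is $y_i\in A'$ with $-x_i/2\le y-y_i\le x_i/2$. A subsequence of $y_i$ converges to some $y'\in A'$ with $-u/2\le y-y'\le u/2$. Since $G$ is a face, $y-y'$ lies in $B$, and it has norm at most $1/2$. So the subspace $A'\cap B$ comes within $1/2$ of every unit vector of $B$. It is therefore all of $B$.
\end{proof}

The next lemma is our version of Breslin's argument.

\begin{lem}\label{drift}
Let $\mathcal K$ be a $\Gamma$-invariant family of $k$-cones that is closed under the limits of Lemma \ref{compact}. Either $\mathcal K$ is locally finite, or it contains two distinct cones with the same base or the same apex.
\end{lem}

\begin{proof}
Suppose that $\mathcal K$ is not locally finite. Then there are cones $C_i\to C$ in $\mathcal K$ with $C_i\neq C$. Write an interior point of $C$ as $u+w$, with $u\in U$ and $w\in L$. Put
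\[
x(t)=e^tu+w,\qquad f_i(t)=\max\{\rho_{x(t)}(U,U_i),\ \rho_{x(t)}(L,L_i)\}.
\]
Then $f_i\to0$ uniformly on compact sets. If $f_i\le1/4$ on $[0,\infty)$ for some $i$, then Lemma \ref{asym}, applied to the points $u+e^{-t}w$, shows that $C$ and $C_i$ have the same base.

Otherwise, for large $i$ there is a first time $t_i>0$ with $f_i(t_i)=1/4$, and $t_i\to\infty$. The vectors $e^{t_i}u$ and $w$ have norm at most one at $x(t_i)$. So $W_i$ contains a vector within $1/2$ of $x(t_i)$ in that norm. Hence $C_i$ passes within a bounded Hilbert distance of $x(t_i)$.

Move $x(t_i)$ into a fixed compact subset of $\Omega$ by elements $\gamma_i\in\Gamma$. By Lemma \ref{compact}, a subsequence of the pairs $(\gamma_iC,\gamma_iC_i)$ converges to a pair of cones in $\mathcal K$. For this pair, the corresponding function $f$ satisfies $f(0)=1/4$ and $f\le1/4$ on $(-\infty,0]$. The first condition shows that the two cones are distinct. The second shows, by Lemmas \ref{apex}(iii) and \ref{asym}, that they have the same apex.
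\end{proof}

We can now prove the two parts of the theorem.

\medskip
\noindent\textbf{Part (a).} Let $\mathcal K$ be the family of $k$-cones that are simplices. Take one with apex $\R_+w$. By Lemma \ref{apex}(i), the extreme rays of $w^\perp$ correspond to the facets of the simplex through $w$. If $\phi$ spans such a ray, then the face $K\cap\ker\phi$ contains the corresponding facet. The facet has dimension $k$, so the two are equal. These facets generate the simplex, so the simplex is determined by its vertex $\R_+w$.

Any vertex can serve as the apex. Thus two $(k+1)$-simplices with a common vertex coincide, and distinct members of $\mathcal K$ share neither a base nor an apex. By Lemma \ref{drift}, $\mathcal K$ is locally finite.

\medskip
\noindent\textbf{Part (b).} Since $k=n-2$, the domains $\Omega$ and $\Omega^*$ are not symmetric, so \eqref{blayac} holds for both. By Lemmas \ref{dual} and \ref{drift}, it is enough to show that in either domain no two distinct $k$-cones have the same apex.

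Suppose that $F\oplus\R_+w$ and $F'\oplus\R_+w$ are distinct $k$-cones. By Lemma \ref{apex}, the plane $N_w$ is a complement to both $U$ and $U'$. Moreover, there is a linear map $\nu:U\to N_w$ such that $u\mapsto u+\nu(u)$ takes $F$ onto $F'$. If $\nu(U)\subset\R w$, then the two sections coincide. So do their bases, which are generated by the extreme rays other than $\R_+w$. This is excluded. Since the relative boundary $\bd F$ spans $U$, the open subset
\[
O=\{u\in\bd F:\nu(u)\notin\R w\}
\]
is nonempty. It is a topological manifold of dimension $k$.

For $u\in O$, some nonzero $\phi\in w^\perp$ vanishes on $u$. It also vanishes on $\nu(u)$ and $w$. Hence
\[
(u,s,t)\mapsto u+s\,\nu(u)+tw,\qquad u\in O,\quad 0<s<1,\quad t>0,
\]
is a continuous injection into $\bd K\setminus0$. Both sides are manifolds of dimension $k+2=n$, so the image is open by invariance of domain. No point of the image is on an extreme ray. This contradicts \eqref{blayac}.

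\medskip
Finally, $k$-cones exist, and they are triangles if $k=1$. If $k=n-1$, a $k$-cone is all of $K$, so $\Omega$ is reducible. The last statement of the theorem now follows from (a), (b) and Lemma \ref{join}. \hfill$\Box$

\section{Proof of Theorem \ref{thm2}}

By \cite{Be1} we may assume that $\Omega$ is not strictly convex, so $k\geq1$. Theorem \ref{thm1} covers every case with $n\le4$, and leaves only $n=5$, $k=2$. Suppose, for contradiction, that in this case $\Gamma$ contains no $\Z^2$. By Section 2, $\Omega$ is irreducible and not symmetric, and no $2$-cone is periodic. The same is true of $\Omega^*$. By Lemmas \ref{drift} and \ref{dual}, after possibly replacing $\Omega$ by $\Omega^*$, two distinct $2$-cones have the same base.

Let $F$ be a face of dimension two. We claim that $F$ and $F^*$ are strictly convex. If either had a face of dimension one, the rescaling in the proof of Lemma \ref{zoom} would give linear images of it converging to a triangle. In both cases linear images of $F$ converge to a triangle. Since $F\oplus\R_+$ is isomorphic to a section, Lemma \ref{benz} would give a properly embedded $3$-simplex. This simplex would be periodic by Theorem \ref{thm1}(a), a contradiction. It follows that
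\begin{equation}\label{lines}
\text{two distinct faces of positive dimension share at most one ray.}
\end{equation}

Call an ordered pair $(E,F)$ of two-dimensional faces a \emph{hinge} if $E\cap F$ is a ray $\R_+q$, the spans $U_E$ and $U_F$ meet only in $\R q$, and $E+F$ is a section. This section has dimension four. If $p\in\bd E\setminus\R q$, then intersecting it with $\R p\oplus U_F$ shows that $F\oplus\R_+p$ is a $2$-cone. Likewise $E\oplus\R_+r$ is a $2$-cone for every $r\in\bd F\setminus\R q$. After rescaling $q$, every interior point of $E+F$ has the form $p+q+r$ with $p$ and $r$ as above.

\medskip
\noindent\textbf{Step 1:} There is a hinge.

\medskip
Let $F\oplus\R_+w$ and $F\oplus\R_+w'$ be distinct $2$-cones, and let $U=\spn F$. The only extreme ray of the first cone outside $F$ is $\R_+w$, so $W=U\oplus\R w\oplus\R w'$ is a direct sum. Put $D=K\cap W$. Identify $W^*$ with $U^*\oplus\R^2$ by evaluating on $w$ and $w'$. Fix $x_0$ in the relative interior of $F$ and define
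\[
\Delta=\{\phi\in F^*:\phi(x_0)=1\},\qquad B_\phi=\{b\in\R^2:(\phi,b)\in D^*\}.
\]
Then $\Delta$ is a compact, strictly convex planar set. Each $B_\phi$ is a closed convex subset of the closed positive quadrant.

By Lemma \ref{apex}(i), each $\phi\in\Delta$ has a unique extension $\hat\phi\in w^\perp$, and $\hat\phi$ depends linearly on $\phi$. The function $\hat\phi(w')$ is nonnegative on $\Delta$, and it is not identically zero by Lemma \ref{apex}(iii). So it is positive at all but at most one point of $\bd\Delta$. At such a point $B_\phi$ contains $(0,\hat\phi(w'))$. Using $w'$ in place of $w$, it also contains a point $(\sigma,0)$. It is invariant under adding $(\ell(w),\ell(w'))$, where $\ell\in K^*$ is a nonzero functional vanishing on $F$, and this vector has positive entries. Thus $B_\phi$ is unbounded, has nonempty interior, and contains no line.

Since $D^*$ is closed, the functions $\phi\mapsto\operatorname{dist}(z,B_\phi)$, for $z\in\mathbb{Q}^2$, are lower semicontinuous. Their restrictions to $\bd\Delta$ are therefore all continuous on a residual set. Choose $\phi_0$ in this set with $\hat\phi_0(w')>0$. By strict convexity, every point of $\Delta$ near $\phi_0$ lies on a chord whose endpoints are near $\phi_0$. Since $D^*$ is convex and closed, we conclude that
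\begin{equation}\label{cont}
B_\phi\to B_{\phi_0}\quad\text{as $\phi\to\phi_0$ in $\Delta$.}
\end{equation}

Choose affine coordinates $(\xi,\eta)$ in the plane of $\Delta$ with $\phi_0=0$ and $\Delta\subset\{\eta\geq0\}$. For large $i$, let $\alpha_i$ be a linear map in these coordinates that multiplies $\eta$ by $i$ and takes the chord $\Delta\cap\{\eta=1/i\}$ to $[-1,1]\times\{1\}$. The set $\alpha_i\Delta$ contains the triangle with vertices $0$ and $(\pm1,1)$, and it satisfies $|\xi|\le\eta$ wherever $\eta\geq1$. So a subsequence converges to an unbounded closed convex set $\Delta_\infty$ that has nonempty interior and contains no line.

The part of $\alpha_i\Delta$ in any bounded set pulls back to a subset of $\Delta$ shrinking to $\phi_0$. By \eqref{cont}, the images of $D^*\cap\{\phi(x_0)=1\}$ under $\alpha_i\times\mathrm{id}$ converge to the product $\Delta_\infty\times B_{\phi_0}$. Dualizing, linear images of $D$ converge to the cone of nonnegative affine functions on this product.

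That cone is $E_\infty+F_\infty$, where $E_\infty$ and $F_\infty$ are the cones of nonnegative affine functions on $B_{\phi_0}$ and on $\Delta_\infty$. Each is sharp and spans a three-dimensional space, and the two spans meet in the constants. Each lies in the boundary of the sum, because the other factor is unbounded. By Lemma \ref{benz}, the sum is isomorphic to a section. Since $k=2$, the images of $E_\infty$ and $F_\infty$ are faces, and they form a hinge.

\medskip
\noindent\textbf{Step 2:} There are hinges $(E,F)$ and $(E',F)$ with $E\neq E'$.

\medskip
We first check that hinges are compact in the sense of Lemma \ref{compact}. Suppose that hinges $(E_i,F_i)$ contain points $p_i+q_i+r_i\to x\in\inte K$. Along a subsequence the three vectors converge to $p,q,r$. By Lemma \ref{compact}, we may also assume that $F_i\oplus\R_+p_i$ and $E_i\oplus\R_+r_i$ converge to $2$-cones $F\oplus\R_+p$ and $E\oplus\R_+r$. We have $q\neq0$, because $p+r\in\bd K$. Since $p\in E\setminus F$, \eqref{lines} gives $E\cap F=\R_+q$.

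If $U_E\cap U_F$ were a plane, then $F$ would be a two-dimensional face of $E\oplus\R_+r$ containing $r$. There is no such face, because $E$ is strictly convex. So $U_{E_i}+U_{F_i}\to U_E+U_F$, and the sections $E_i+F_i$ converge to the section $E+F$. Thus $(E,F)$ is a hinge.

If the family of hinges were locally finite, a subgroup of $\Gamma$ would divide a four-dimensional domain that is not strictly convex. It would contain $\Z^2$ by Theorem \ref{thm1}. So there are hinges $(E_i,F_i)\to(E,F)$, all different from $(E,F)$. Write an interior point of $E+F$ as $p+q+r$. For $(a,c)\in\R^2$, put $x=x(a,c)=e^ap+q+e^cr$ and
\[
f_i(a,c)=\max\{\rho_x(U_E,U_{E_i}),\ \rho_x(U_F,U_{F_i}),\ \rho_x(\R q,\R q_i)\}.
\]
Then $f_i\to0$ uniformly on compact sets. We cannot have $f_i\le1/4$ everywhere, since Lemma \ref{asym} would then give $E_i=E$ and $F_i=F$. So there is a largest closed disc about the origin on which $f_i\le1/4$. Its radius tends to infinity, and $f_i=1/4$ at some point $(a_i,c_i)$ of its boundary. There the span of $E_i+F_i$ contains a vector within $3/4$ of $x(a_i,c_i)$ in the order norm.

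As in Lemma \ref{drift}, translate $x(a_i,c_i)$ into a compact set and pass to a limit. We obtain two distinct hinges, which we call $(E,F)$ and $(E',F')$, and an interior point $p+q+r$ of the first. The corresponding function $f$ is at most $1/4$ on a closed half-plane
\[
\{(a,c):\lambda a+\mu c\geq0\}.
\]

If $\lambda\le0$, the half-plane contains $(-t,0)$ for all $t\geq0$. The points $x(-t,0)$ decrease to $q+r$, which is in the relative interior of $F$. So $F'=F$ by Lemma \ref{asym}. In the same way, $E'=E$ if $\mu\le0$.

Now suppose that $\lambda,\mu>0$. Lemma \ref{asym}, applied to the points $e^{-t}x(0,t)\to r$, gives $r\in F'$. Let $q'$ span $E'\cap F'$. Choose $\ell\in K^*$ with $K\cap\ker\ell=F$. Since $p+r\in\bd K$, we can also choose $m\in K^*$ with $m(p)=m(r)=0$ and $m(q)=1$. At the point $x=x(-t,\lambda t/\mu)$ we have $\|q\|_x\le1$. So there is $s_t\in\R$ with $-x/4\le q-s_tq'\le x/4$. Applying $m$ and $\ell$ gives
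\[
|1-s_t\,m(q')|\le1/4,\qquad |s_t\,\ell(q')|\le e^{-t}\ell(p)/4.
\]
The first inequality shows that $m(q')\neq0$ and that $s_t$ is bounded away from zero. The second then gives $\ell(q')=0$. So $F$ and $F'$ both contain the independent vectors $q'$ and $r$, and $F'=F$ by \eqref{lines}.

In every case $E'=E$ or $F'=F$. The definition of a hinge is symmetric, so Step 2 follows.

\medskip
\noindent\textbf{Step 3:} The extreme points of $\overline\Omega$ are not dense in $\bd\Omega$.

\medskip
Take the hinges from Step 2. We work in the affine chart given by an element of $\inte K^*$, so that rays become points. Let
\[
p\in\bd E\setminus(F\cup E'),\qquad r\in\bd F\setminus(E\cup E').
\]
By \eqref{lines}, this removes at most two points from each circle.

The $2$-cones over $E$ and $E'$ with apex $r$ have their bases identified by projection along $N_r$, by Lemma \ref{apex}. Let $p'\in\bd E'$ correspond to $p$. A nonzero functional in $r^\perp$ that vanishes at $p$ also vanishes at $p'$. So $p$, $r$ and $p'$ lie in a common face $\Lambda$. They are three distinct extreme points, so they are not collinear, and $\Lambda$ has dimension two.

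By \eqref{lines}, $\Lambda$ is the only face containing both $p$ and $r$. It differs from $E$, $F$ and $E'$, so it meets them exactly in $p$, $r$ and $p'$. It follows that $\Lambda$ determines the pair $(p,r)$. It also follows that $p'$ depends continuously on $(p,r)$. Indeed, a limit of triangles in $\bd\Omega$ lies in $\bd\Omega$, so any limit of the points $p'$ lies in both $E'$ and the face through the limiting $p$ and $r$.

Consider the map
\[
(p,r,s,t)\mapsto(1-s-t)p+sr+tp',\qquad s,t>0,\quad s+t<1.
\]
It is continuous. It is injective, because its value lies in the relative interior of $\Lambda$. Its domain and its target $\bd\Omega$ are both $4$-manifolds, so its image is open by invariance of domain. The image contains no extreme point. This contradicts \eqref{blayac}. \hfill$\Box$

\end{document}
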